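# The inverse boundary value problem for the Dirac operator with $L^3$ potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Cauchy data of the Pauli Dirac operator on an arbitrary bounded open set in $\mathbb R^3$ determine the magnetic field and the electric potentials when all coefficients lie in the scale-invariant space $L^3$. No smallness, continuity or boundary regularity is assumed.

## 1. Introduction

Let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices, $D=-i\nabla$, and $\Omega\subset\mathbb R^3$ a bounded open set. For $A\in L^3(\Omega;\mathbb C^3)$ and $M\in L^3(\Omega;\mathbb C^{N\times N})$, consider
$$\mathcal L_{A,M}=\sigma\cdot(D+A)+M .$$
It acts on functions with values in $\mathbb C^2\otimes\mathbb C^N$, with $\sigma$ acting on the first factor and $M$ on the second. As in [ST1], put $\mathcal H(\Omega)=\{u\in L^2:\sigma\cdot Du\in L^2\}$ and define the Cauchy data set
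$$C_{A,M}=\{u+H^1_0(\Omega):\ u\in\mathcal H(\Omega),\ \mathcal L_{A,M}u=0\}.$$

**Theorem 1.** *Let $\Omega\subset\mathbb R^3$ be any bounded open set. Let $A_1,A_2,M_1,M_2\in L^3(\Omega)$, extended by zero. If $C_{A_1,M_1}=C_{A_2,M_2}$, then $\nabla\times A_1=\nabla\times A_2$ in $\mathcal D'(\mathbb R^3)$ and $M_1=M_2$.*

After its two block rows are exchanged, the Pauli Dirac operator of [ST1] is the case $N=2$, $M=\begin{pmatrix}0&q_-\\ q_+&0\end{pmatrix}$. Thus **its Cauchy data determine $\nabla\times A$, $q_+$ and $q_-$ for all $A,q_\pm\in L^3(\Omega)$.**

### Previous results

Nakamura and Tsuchida [NT] proved uniqueness for smooth coefficients. Salo and Tzou [ST1] proved it for Lipschitz coefficients, with $A$ real, on $C^1$ domains. To my knowledge this has remained the best regularity result for the Dirac problem. Later work treats partial data [ST2] and real-analytic geometries [V1, V2].

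For the closely related magnetic Schrödinger operator, Krupchyk and Uhlmann [KU] treat $A,q\in L^\infty$. Haberman [H2] treats $q\in W^{-1,3}$ and $A$ *small* in $W^{s,3}$ with $s>0$; he needs $s>0$ because of logarithmic divergences. Critical regularity has been reached for the conductivity equation [H1, CJLT], where the first-order coefficient is a gradient and can be transformed away.

### What is new

Theorem 1 replaces $W^{1,\infty}$ by $L^3$, removes all assumptions on $\partial\Omega$, and allows complex $A$ and an arbitrary matrix $M$. Its hypothesis on $A$ is also strictly weaker than those of [KU] and [H2].

The $L^3$ norm is invariant under the scaling of the equation, and $3$ is the least exponent $p$ for which $L^p$ potentials map $H^1_0$ to $L^2$. It is also the exponent in Wolff's unique continuation theorem [W]. We do not claim that uniqueness fails below $L^3$.

### Method

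We average over complex phases of size $T$, following [HT, H1, H2]. For an $L^3$ potential, the perturbative estimate then fails on only $o(\log T)$ dyadic cubes. We place a logarithmic weight at each such cube and build a Faddeev kernel adapted to these weights. The construction is modelled on weighted Cauchy kernels [BA]; Carleman weights adapted to the potential appear in [KT].

Off a union of slabs of small total width, the weights cost only $T^{o(1)}$, and we choose amplitudes that vanish on the slabs. A null-form estimate then gives the accuracy needed to recover $M$.

## 2. Preliminaries

After a dilation, $\overline\Omega\subset B_0=B(0,1/4)$. Put $B=B(0,1/2)$. Dot products are bilinear. Fix a smooth $\psi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\beta(t)=\psi(t)-\psi(2t)$.

### 2.1 The integral identity

**Lemma 2.** *Let $V\in L^3(B)$ be matrix valued. If $u\in L^2_{loc}(B)$, $Vu\in L^p_{loc}(B)$ for some $1<p\le2$, and $(\sigma\cdot D+V)u=0$, then $u\in H^1_{loc}(B)$.*

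*Proof.* By ellipticity, $u\in W^{1,p}_{loc}$. Write $V=V'+V''$ with $V'$ bounded and $\|V''\|_3$ small. The operator $\sigma\cdot D+i+V'':W^{1,q}(\mathbb R^3)\to L^q$ is inverted by the same Neumann series for $q=p$ and $q=2$. For $\eta\in C_c^\infty(B)$ it maps $\eta u$ into $L^p\cap L^2$. ∎

Write an element of $\mathbb C^2\otimes\mathbb C^N$, or a $2N\times N$ matrix, as a pair of blocks $u=(u^1,u^2)$. Set $[v,u]=(v^1)^tu^2-(v^2)^tu^1$. Then
$$[\sigma_jv,u]=-[v,\sigma_ju],\qquad [v,Mu]=[M^tv,u].$$
So $\mathcal L_{-A,M^t}$ is the formal transpose of $\mathcal L_{A,M}$.

Equality of the Cauchy data implies the following property.

**(H)** For each $u_1\in H^1_{loc}(B)$ with $\mathcal L_{A_1,M_1}u_1=0$, there is $u'\in H^1_{loc}(B)$ with $\mathcal L_{A_2,M_2}u'=0$ and $u'=u_1$ outside $B_0$.

Indeed, add to $u_1$ the zero extension of the appropriate element of $H_0^1(\Omega)$.

Put $V_j=\sigma\cdot A_j+M_j$. Since $\mathcal L_{A_2,M_2}(u'-u_1)=(V_1-V_2)u_1$, property (H) gives
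$$\int[u_2,(V_1-V_2)u_1]\,dx=0 \tag{1}$$
whenever $u_j\in H^1_{loc}(B)$, $\mathcal L_{A_1,M_1}u_1=0$ and $\mathcal L_{-A_2,M_2^t}u_2=0$.

### 2.2 Random phases

Let $T=2^L$, where the integer $L$ tends to infinity. Independently choose $\tau$ uniformly in $[T,2T]$ and a Haar-random positive orthonormal frame $(e_1,e_2,e_3)$. For a vector $c$ write $c_j=c\cdot e_j$ and $c_\pm=c_1\pm ic_2$. Put
$$\zeta=\tau(e_1+ie_2),\qquad \mathcal D_\zeta=\sigma\cdot(D+\zeta),\qquad p(\xi)=(\xi+\zeta)^2=|\xi|^2+2\tau\xi_+ .$$

The zero set of $p$ is the circle $\Sigma=\Sigma_\zeta=\{\xi_2=0,\ |\xi+\tau e_1|=\tau\}$, which passes through $0$. Let $\Sigma^\mu$ be its closed $\mu$-neighbourhood. With $\varrho=((\xi_1+\tau)^2+\xi_3^2)^{1/2}$ we have $p=(\varrho-\tau+i\xi_2)(\varrho+\tau-i\xi_2)$. Hence
$$|p(\xi)|\ge|\xi+\zeta|\operatorname{dist}(\xi,\Sigma)\ge\tau\operatorname{dist}(\xi,\Sigma). \tag{2}$$

"With high probability" means with probability tending to $1$, and "fixed" means non-random. We write $X\prec Z$ if, for each $\delta>0$, $|X|\le T^\delta Z$ with high probability. When such an inequality is asserted for all functions in a class, the event is the same for all of them. Note that $\mathbb E|X|\lesssim L^C$ implies $X\prec1$.

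**Lemma 3.**

(a) *For fixed $\xi$ and $\mu>0$, $\ \mathbb P(\xi\in\Sigma^\mu)\lesssim\mu^2/(\mu+|\xi|)^2$.*

(b) *For fixed $k$ and $1\le\lambda\le\mu\le T$, $\ \mathbb E|\Sigma^\lambda\cap(\Sigma^\mu-k)|\lesssim T\lambda^2\mu^2/(\mu+|k|)^2$.*

(c) *For fixed $0\le w\in L^2$ and $1\le\mu\le2T$, there is a random variable $X$, depending only on $e_2$, such that $\mathbb EX^2\lesssim L\mu^3\|w\|_2^2$ and $\int w|u|^2\le X\|u\|_2^2$ whenever $\hat u$ is supported in a translate of $\Sigma^\mu$.*

*Proof.* (a) Assume $\mu\le|\xi|$ and put $s=|\xi|/T$. The vector $(\xi_1,\xi_2,\xi_3)/\tau$ has density $O(s^{-3})$ in the ball of radius $s$. The $\mu/T$-neighbourhood of a unit circle meets this ball in volume $O(s\mu^2/T^2)$.

(b) Cover $\Sigma^\lambda$ by $O(T/\lambda)$ balls of radius $2\lambda$, centred at points $\xi^{(j)}\in\Sigma$ with fixed angular positions. We have $\Sigma_\zeta-\xi^{(j)}=\Sigma_{\zeta+\xi^{(j)}}$, and $\zeta+\xi^{(j)}$ has the same law as $\zeta$. Apply (a) to the events $\xi^{(j)}+k\in\Sigma^{3\mu}$.

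(c) The function $H=\widehat{|u|^2}$ is supported where $|k_2|\le2\mu$ and $|k|\lesssim T$. For $K\ge\mu$, decompose $u=\sum u_I$ over frequency cubes of side $K$. Only neighbouring cubes contribute to $H$ on $|k|\le K$, and $\|u_I\|_\infty\lesssim(K\mu^2)^{1/2}\|u_I\|_2$. Thus $\int_{|k|\le K}|H|^2\lesssim K\mu^2\|u\|_2^4$. Summing over dyadic $K$ gives
$$\int(1+|k|/\mu)^{-1}|H|^2\lesssim L\mu^3\|u\|_2^4 .$$
By Cauchy–Schwarz we may take
$$X^2=CL\mu^3\int_{|k_2|\le2\mu}(1+|k|/\mu)|\hat w|^2 .$$
Finally, $\mathbb P(|k_2|\le2\mu)\lesssim(1+|k|/\mu)^{-1}$. ∎

## 3. Solvability with an $L^3$ potential

For a weight $U\ge1$ on $B$, define
$$\|f\|_{Y(U)}=\inf_{f=f_0+f_1}\Big(\|U^{-1/3}f_0\|_{L^2(B)}+T^{1/9}\|f_1\|_{L^{18/11}(B)}\Big).$$

**Proposition 4.** *Let $1\le U\in L^3(B)$. There are a sequence $L\to\infty$ and numbers $\delta_L\to0$ such that, with high probability along this sequence, there is $\chi\in C^\infty(\mathbb R;[0,1])$ satisfying*
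$$|\{\chi\ne1\}|\le\delta_L,\qquad|\chi^{(j)}|\le C_jL^{2j},$$
*with the following property. For every matrix potential with $|V|\le U$, and every $f\in Y(U)$ vanishing where $x_3\notin\operatorname{supp}\chi$, the equation $(\mathcal D_\zeta+V)r=f$ has a solution in $B$ with*
$$\|U^{2/3}r\|_{L^2(B)}\le T^{\delta_L}\|f\|_{Y(U)} .$$

The proof occupies this section. Conjugating by the unimodular function $e^{i\tau x_1}$, we replace $\mathcal D_\zeta$ by $\mathcal D=\sigma\cdot(D+i\tau e_2)$. Put
$$P=\mathcal D^2,\qquad\omega=\omega(\theta)=e_1\cos\theta+e_3\sin\theta,\qquad R_*=L^{C_0}/T .$$
The absolute constant $C_0\ge5$ is chosen last, and exponents in bounds $L^C$ do not depend on it. Integrals in $\theta$ are over $[0,2\pi]$. The letter $R$ denotes a dyadic number in $[1/(2T),1]$.

### 3.1 The Faddeev kernel

For $X\in\mathbb R^3$ let $Z=(\omega+ie_2)\cdot X$, and define
$$k(X,\theta)=\frac{i}{8\pi^2Z}\big(1-\psi(\tau|X|)\big)\big(1-\psi(4|Z|/|X|)\big).$$
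Then $|\partial_X^\alpha\partial_\theta^jk|\lesssim|X|^{-1-|\alpha|}$. Put $K_0(X)=|X|^{-2}\langle\tau X\rangle^{-4}$.

**Lemma 5.** *The operator $P$ has a fundamental solution of the form $G=G_0+\int e^{i\tau\omega\cdot X}k\,d\theta$, where $\tau|G_0|+|\nabla G_0|\lesssim K_0$.*

*Proof.* By scaling take $\tau=1$. Set
$$G=\frac{e^{X_2}}{4\pi}\Big(\frac1{|X|}+\frac i{2\pi}\int\frac{e^{iZ}-1}{Z}\,d\theta\Big).$$
Entire functions of $Z$ are harmonic in $X$. Hence $PG=\delta$, and the bound holds for $|X|\le2$.

For $X_2\ne0$, the identity $\frac1{2\pi}\int Z^{-1}d\theta=\operatorname{sgn}(X_2)/(i|X|)$ gives
$$G=\frac{1_{X_2<0}\,e^{X_2}}{2\pi|X|}+\frac i{8\pi^2}\int\frac{e^{i\omega\cdot X}}Z\,d\theta .$$
Let $|X|\ge2$, $t=X_2/|X|$ and $H(v)=\psi(4\sqrt v)(1-v)^{-1/2}$. Substitute $u=\omega\cdot X/|X|$, which has two branches, and use
$$\int_{\mathbb R}\frac{e^{i|X|u}}{u+it}\,du=2\pi i\,1_{X_2<0}\,e^{X_2}.$$
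This yields
$$G_0=\frac i{4\pi^2|X|}\int_{\mathbb R}e^{i|X|u}\,\frac{H(u^2+t^2)-1}{u+it}\,du .$$
Since $H(0)=1$, the amplitude is smooth in $(u,t)$ and is a symbol of order $-1$ in $u$. Integration by parts shows that $G_0$ and $\nabla G_0$ decay rapidly. ∎

### 3.2 Logarithmic weights

Consider $n\le L$ points $x^{(j)}$ and radii $R_j\in[R_*,1]$, with repetitions allowed. Put
$$\rho_j(x)=(|x-x^{(j)}|^2+R_j^2)^{1/2},\qquad\rho=\min(1,\rho_1,\dots,\rho_n),\qquad h=\sum_j\log\rho_j .$$
Define isometries $J_j(x):\mathbb C^3\to\mathbb C^7$, with real matrices, by
$$J_j(x)c=\rho_j(x)^{-1}\big((x-x^{(j)})\cdot c,\ (x-x^{(j)})\times c,\ R_jc\big).$$
With $\nu=(\omega+ie_2)/\sqrt2$, let
$$J=\bigotimes_jJ_j,\qquad\mathbf v(\theta)=\nu^{\otimes n},\qquad\Phi(x,\theta)=J(x)\mathbf v(\theta),\qquad F=e^h\Phi .$$

The vector $\mathbf v$ is a trigonometric polynomial of degree at most $n$, with $|\mathbf v|=1$. Since $\nu'\cdot\bar\nu=0$, we have $|\mathbf v'|^2=n/2$.

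Each factor $\rho_jJ_j\nu$ of $F$ is affine in $x$. It is annihilated by $\nu\cdot\nabla$, because $\nu\cdot\nu=0$ and $\nu\times\nu=0$. Also, $J_j$ depends linearly on the unit vector $(x-x^{(j)},R_j)/\rho_j$. Therefore
$$\nu\cdot\nabla F=0,\qquad|\partial_x^\alpha F|\le(n/\rho)^{|\alpha|}e^h,\qquad\|J(x)-J(y)\|\le\frac{2n|x-y|}{\rho(x)} . \tag{3}$$

### 3.3 Weighted extension estimates

For vector-valued $g\in L^2(d\theta)$, put
$$\mathcal Eg(x)=\int e^{i\tau\omega\cdot x}g(\theta)\,d\theta,\qquad\mathcal E_\Phi g(x)=\int e^{i\tau\omega\cdot x}\,\Phi(x,\theta)\cdot g(\theta)\,d\theta .$$
Constants below do not depend on the dimension of the vector space.

For $w\ge0$ supported in a cube of side $5R$, let $\mathcal N_R(w)$ be the least constant such that
$$\int w|\mathcal Eg|^2\le\mathcal N_R(w)\,R^2\tau^{-1}\|g\|_2^2 .$$
It is monotone, subadditive and translation invariant.

Multiply $\mathcal Eg$ by a Schwartz function at scale $R$ which has modulus at least $1$ on the cube and spectrum in $|\xi|\le1/R$. By Plancherel and Schur's test, the product has squared $L^2$ norm $O(R^2\tau^{-1}\|g\|_2^2)$. Its spectrum lies in a translate of $\Sigma^{1/R}$. Using Lemma 3(c), we obtain
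$$\mathcal N_R(w)\lesssim\|w\|_\infty,\qquad\mathbb E\,\mathcal N_R(w)^2\lesssim LR^{-3}\|w\|_2^2 . \tag{4}$$
The second bound is for fixed $w$, and holds for each value of $\tau$.

**Lemma 6.** *Let $w\ge0$ be supported in a cube $Q^*$ of side $5R$. For every family as in §3.2,*
$$\int_{Q^*}(1+w)|\mathcal E_\Phi g|^2\lesssim\big(1+\mathcal N_R(w)+L^{1/2}R^{-3/2}\|w\|_2\big)R^2\tau^{-1}\|g\|_2^2 .$$

*Proof. The unweighted term.* We may assume that $g$ is supported in $|\theta-\theta_0|\le\pi/4$. On a line $x=x^0+t\omega'(\theta_0)$, substitute $\xi=\tau\sin(\theta-\theta_0)$. Writing $\mathbf v=\sum_{|l|\le n}\mathbf v_le^{il\theta}$, we get
$$\mathcal E_\Phi g=\sum_l\mathbf v_l\cdot J^tm_l(D_t)u,\qquad\|u\|_{L^2(\mathbb R)}^2\lesssim\tau^{-1}\|g\|_2^2 .$$
Here $m_l(\xi)$ is $e^{il\theta(\xi)}$ times a fixed cutoff in $\xi/\tau$. Thus $\int|t\,\check m_l(t)|\,dt\lesssim L^3/\tau$.

By (3), the commutators $[J^t,m_l(D_t)]$ have total norm $O(L^5/(\tau R_*))=O(1)$. What remains is the multiplier $\sum_lm_l\mathbf v_l$, of length at most $1$, applied to $J^tu$. Hence the integral of $|\mathcal E_\Phi g|^2$ over the line is $O(\tau^{-1}\|g\|_2^2)$. Integrate over the parallel lines meeting $Q^*$.

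*The weighted term.* Split the circle into $\lceil L^{1/2}\rceil$ equal arcs $I_i=[\theta_i,\theta_i+\ell]$. For $0\le t\le1$, let $g_{i,t}$ be the restriction of $g$ to $[\theta_i+t\ell,\theta_i+\ell]$. Since $\ell|\partial_\theta\Phi|\lesssim1$, the fundamental theorem of calculus gives
$$|\mathcal E_\Phi g|\lesssim\sum_i|\mathcal Eg_{i,0}|+\int_0^1\sum_i|\mathcal Eg_{i,t}|\,dt .$$
So it suffices to bound $\sum_{i,j}\int w|\mathcal Eg_i||\mathcal Eg_j|$ for $g_i$ supported in $I_i$.

Pairs with $\operatorname{dist}(\theta_i-\theta_j,\pi\mathbb Z)\le3\ell$ contribute $O(\mathcal N_R(w)R^2\tau^{-1}\sum\|g_i\|_2^2)$. For any other pair, the map $(\theta,\theta')\mapsto\tau(\omega(\theta)+\omega(\theta'))$ is at most two-to-one on $I_i\times I_j$, with Jacobian comparable to $\tau^2|\sin(\theta_i-\theta_j)|$. Plancherel in the planes $x_2=\text{const}$ gives
$$\|\mathcal Eg_i\otimes\mathcal Eg_j\|_{L^2(Q^*)}\lesssim R^{1/2}\tau^{-1}|\sin(\theta_i-\theta_j)|^{-1/2}\|g_i\|_2\|g_j\|_2 .$$
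The sum of $|\sin(\theta_i-\theta_j)|^{-1/2}$ over these $j$ is $O(L^{1/2})$. Cauchy–Schwarz and Schur's test finish the proof. ∎

### 3.4 Choice of the points

Let $\varepsilon\in(0,1)$ be a small absolute constant, to be fixed in §3.6. Let $Q$ range over the dyadic cubes of side $R$ that meet $B$, in a fixed grid, and put $Q^*=5Q$. Define
$$t_R=\varepsilon^{-1}RU1_B,\qquad w_Q=t_R^{17/12}\,1_{Q^*\cap\{t_R>1\}},$$
$$b_Q=\mathcal N_R(w_Q)+L^{1/2}R^{-3/2}\|w_Q\|_2 .$$
**Take the centre of each $Q$, with radius $R$, exactly $m_Q=\lfloor b_Q\rfloor$ times.** Thus $n=\sum_R\sum_Qm_Q$.

By (4), at each scale,
$$\mathbb E\sum_Qb_Q^2\lesssim Lc_R,\qquad c_R=R^{-3}\int_{t_R>1}t_R^{17/6}.$$
Since $17/6<3$, the sum of $c_R$ over all dyadic $R$ is $O(\varepsilon^{-3}\|U\|_3^3)$.

The expected number of points at scale $R$ is $O(Lc_R)$, because $m_Q\le b_Q^2$. For each fixed $R$ it is also $O_R(L^{1/2})$, because $m_Q\le b_Q$. Dominated convergence gives $\mathbb En=o(L)$.

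Next put $\epsilon_L=L\sum_{1/(2T)\le R<R_*}c_R$. The scale $R=2^{-j}$ occurs in this sum for $O(\log j)$ values of $L$, all comparable to $j$. Hence $\sum_L\epsilon_L/(L\log L)<\infty$, so $\epsilon_L\to0$ along a subsequence. (Compare the averaging over scales in [H2].)

Restrict to this subsequence. There are numbers $\eta_L\to0$ such that, with high probability,
$$n\le\eta_LL\quad\text{and all chosen radii are at least }R_* . \tag{5}$$
The rest of this section is deterministic and assumes (5).

### 3.5 The parametrix

Let $\mathcal D_h=e^{-h}\mathcal De^h$ and $P_h=\mathcal D_h^2$. We identify kernels on $B\times B$ with operators and write $X=x-y$. Put
$$a(x,y,\theta)=\Phi(x,\theta)\cdot\overline{\Phi(y,\theta)},\qquad S(x,y)=G_0(X)+\int e^{i\tau\omega\cdot X}k\,a\,d\theta .$$
Then $\mathcal K:=\mathcal D_hS=\mathcal K_0+\mathcal K_1+\mathcal K_2$, where
$$\begin{aligned}
\mathcal K_0&=\mathcal D_hG_0,\\
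\mathcal K_1&=\tau\int e^{i\tau\omega\cdot X}k_1\,a\,d\theta,\qquad k_1=\sigma\cdot(\omega+ie_2)k+\tau^{-1}\sigma\cdot Dk,\\
\mathcal K_2&=\int e^{i\tau\omega\cdot X}k\,e^{-h(x)}\sum_j\sigma_j\,D_jF(x,\theta)\cdot\overline{\Phi(y,\theta)}\,d\theta .
\end{aligned}$$
By Lemma 5 and the identity $\nu\cdot\nabla F=0$, we have $\mathcal D_h\mathcal K=I+E$, where $E=E_0+E_1+E_2$ and
$$\begin{aligned}
E_0&=(P_h-P)G_0,\\
E_1&=\int(a-1)\,P(e^{i\tau\omega\cdot X}k)\,d\theta,\\
E_2&=\int e^{i\tau\omega\cdot X}e^{-h(x)}\Big(2\sum_jD_jk\,D_jF+kD^2F\Big)\cdot\overline{\Phi(y,\theta)}\,d\theta .
\end{aligned}$$

We claim that
$$|\mathcal K_0|\lesssim K_0(X),\qquad|E_0|+|E_1|\lesssim L^6\rho(x)^{-1}K_0(X). \tag{6}$$
For $\mathcal K_0$ and $E_0$, use $|\nabla h|\le n/\rho\le\tau$ and $|\nabla^2h|\lesssim n/\rho^2$.

For $E_1$, write $P(e^{i\tau\omega\cdot X}k)=e^{i\tau\omega\cdot X}b$. Then $|\partial^j_\theta b|\lesssim\tau|X|^{-2}$, and $b=0$ for $\tau|X|<1$. By (3) and Bernstein's inequality for trigonometric polynomials,
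$$|\partial_\theta^j(a-1)|\lesssim L^{j+1}|X|/\rho(x).$$
This proves (6) for $\tau|X|\le2$. If $\tau|X|>2$, then $b$ is supported in $|Z|\le|X|/2$, because $e^{i\tau Z}/Z$ is harmonic where $Z\neq0$. On that support $|\omega'\cdot X|\ge|X|/2$. Five integrations by parts in $\theta$ give (6).

### 3.6 The main term is small

We show that, with an absolute constant $C$,
$$\|U^{2/3}\mathcal K_1U^{1/3}\|_{L^2(B)\to L^2(B)}\le C\varepsilon . \tag{7}$$

Decompose the kernel into the pieces $\mathcal K_Q=1_Q(x)\beta(|X|/R)\mathcal K_1$, each supported in $Q\times Q^*$. Factor $a=a_Q^{m_Q}\tilde a$. Here $a_Q$ is the amplitude associated with one copy of the centre of $Q$, with radius $R$. The factor $\tilde a=\tilde\Phi(x,\theta)\cdot\overline{\tilde\Phi(y,\theta)}$ is associated with all the remaining points.

For $x\ne y$, the vectors $\rho_j(x)J_j(x)\nu$ and $\rho_j(y)J_j(y)\nu$ are not proportional. Indeed, their last components would force them to be equal, and then $X\cdot\nu=0$ and $X\times\nu=0$. By scaling and compactness, there is an absolute $c>0$ such that
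$$|a_Q|\le e^{-2c}\qquad\text{for }x\in2Q,\quad R/2\le|X|\le2R .$$

Multiply $\beta(|X|/R)k_1a_Q^{m_Q}$ by a cutoff in $x$ which is supported in $2Q$ and equals $1$ on $Q$. The $(x,y)$-derivatives of order $j\le7$ of the product are $O(R^{-1-j}e^{-cm_Q})$. Expanding in a Fourier series of period $10R$ gives, on $Q\times Q^*$,
$$\beta(|X|/R)k_1a_Q^{m_Q}=\sum_{l\in\mathbb Z^6}c_l(\theta)u_l(x)u_l'(y),\qquad\sum_l\|c_l\|_\infty\lesssim R^{-1}e^{-cm_Q}, \tag{8}$$
where $|u_l|=|u_l'|=1$. Thus, entry by entry,
$$\mathcal K_Q=\tau\sum_l1_Qu_l\,\mathcal E_{\tilde\Phi}\,c_l\,\mathcal E_{\tilde\Phi}^*\,u_l'1_{Q^*}.$$

On $B$ put $\gamma_R=\min(t_R,t_R^{-1})^{1/12}$, so that $\sum_R\gamma_R\lesssim1$ pointwise. For $\alpha\in\{1/3,2/3\}$ we have $t_R^{2\alpha}\le\gamma_R(1+w_Q)$ on $Q^*\cap B$. The dual form of Lemma 6 therefore gives
$$\|\mathcal E^*_{\tilde\Phi}(1_{Q^*}U^\alpha f)\|_2^2\lesssim(1+b_Q)R^2\tau^{-1}(\varepsilon/R)^{2\alpha}\int_{Q^*}\gamma_R|f|^2 .$$
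Consequently
$$|\langle U^{2/3}\mathcal K_QU^{1/3}f,f'\rangle|\lesssim\varepsilon(1+b_Q)e^{-cm_Q}\,\|\gamma_R^{1/2}f\|_{L^2(Q^*)}\|\gamma_R^{1/2}f'\|_{L^2(Q^*)} .$$
Our choice of $m_Q$ makes $(1+b_Q)e^{-cm_Q}$ bounded. Summing over $Q$ and $R$ by Cauchy–Schwarz proves (7). We now fix $\varepsilon$ so that $C\varepsilon\le1/4$.

We also have
$$\|U^{2/3}\mathcal K_0U^{1/3}\|_{L^2\to L^2}\to0 . \tag{9}$$
Indeed, convolution with $|X|^{-2}$ maps $L^{18/11}$ to $L^{18/5}$. By Hölder's inequality, the contribution of $\{U>H\}$ in either factor is uniformly small for large $H$. The rest is $O(H\|K_0\|_1)=O(H/\tau)$.

### 3.7 The errors

Put $W=U+\rho^{-1}$ on $B$. Since $\int_B\rho^{-3}\lesssim L^2$, we have $\|W\|_3\le L^C$, and hence $\|f\|_{18/11}\le L^C\|f\|_{Y(W)}$.

For the radial weight $(R/|x|)^{4/3}1_{|x|<R}$, the constant $\mathcal N_R$ does not depend on the frame. So it is $O(L^{1/2})$ by (4). Summing its translates to the points $x^{(j)}$, and using $b_Q\le n+1$, we get
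$$\mathcal N_R\big((RW)^{2\alpha}1_{Q^*\cap B}\big)\le L^C,\qquad\alpha\in\{1/3,2/3\}. \tag{10}$$

Interpolation between $L^2$ and $L^\infty$ gives $\|\mathcal Eg\|_{L^{18/7}(Q^*)}\lesssim(R^2/\tau)^{7/18}\|g\|_2$. Moreover $(R^2/\tau)^{7/9}\le\tau^{2/9}R^{4/3}\tau^{-1}$. By duality, (10) and $\ell^{18/11}\subset\ell^2$, for any functions with $|u_Q|\le1_{Q^*}$,
$$\sum_Q\|\mathcal E^*(u_Qf)\|_2^2\le L^CR^{4/3}\tau^{-1}\|f\|_{Y(W)}^2 . \tag{11}$$

Call $\mathcal A_R=\tau\int e^{i\tau\omega\cdot X}k_R(X,\theta)\,d\theta$ *standard* if $k_R$ is supported in $R/2\le|X|\le2R$ and $|\partial_X^\alpha k_R|\lesssim R^{-1-|\alpha|}$. Separate variables as in (8). Apply (11) on the right, and either (10) or the first bound in (4) on the left. This gives
$$\begin{aligned}
\|W^{2/3}\mathcal A_Rf\|_2&\le L^C\|f\|_{Y(W)},\\
\|\rho^{-2/3}\mathcal A_Rf\|_2&\le L^C\min(1,R/R_*)^{2/3}\|f\|_{Y(W)} .
\end{aligned} \tag{12}$$
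These bounds also hold for vector-valued $f$.

Now expand $\Phi$ and $e^{-h}\partial^\alpha F$ as trigonometric polynomials in $\theta$, and use (3). Each of $\mathcal K_1,\mathcal K_2,E_2$ becomes a sum of $O(L^3)$ terms $\mathcal A_R(X)\,b(x)\cdot b'(y)$ with $\mathcal A_R$ standard and $|b'|\le1$. In the three cases, respectively,
$$|b|\le1,\qquad|b|\le\frac L{\tau R_*},\qquad|b|\le\frac{L^2}{\rho}\Big(\frac1{\tau R}+\frac1{\tau R_*}\Big).$$

For $E_0$ and $E_1$, use (6) and Young's inequality $\|K_0*f\|_2\lesssim\tau^{-2/3}\|f\|_{18/11}$. For $\mathcal K_0$, use the $L^{18/11}\to L^{18/5}$ bound. Since $\|f\|_{Y(W)}\le\|\rho^{1/3}f\|_2$ and $\tau R\ge1/2$, these bounds and (12) yield
$$\begin{aligned}
\|W^{2/3}\mathcal Kf\|_2&\le L^C\|f\|_{Y(W)},\\
\|W^{2/3}\mathcal K_2f\|_2+\|Ef\|_{Y(W)}&\le L^C(\tau R_*)^{-2/3}\|f\|_{Y(W)} .
\end{aligned} \tag{13}$$

### 3.8 End of the proof of Proposition 4

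Take $C_0$ large. By (13), $\mathcal K'=\mathcal K(I+E)^{-1}$ is an exact right inverse of $\mathcal D_h$ on $Y(W)$. By (7), (9) and (13), $\|U^{2/3}\mathcal K'U^{1/3}\|\le1/2$ for large $L$.

So the equation $v=\mathcal K'(e^{-h}f-Vv)$ can be solved by contraction in the norm $\|U^{2/3}v\|_2$. Then $r=e^hv$ solves $(\mathcal D+V)r=f$. Since $e^h\le3^n$ on $B$,
$$\|U^{2/3}r\|_2\le3^nL^C\|e^{-h}f\|_{Y(U)} .$$

If $n=0$, take $\chi=1$. Otherwise $e^{h(x)}\ge|q(x_3)|$, where $q(t)=\prod_j(t-x_3^{(j)})$. Pólya's classical inequality for monic polynomials says that the set $\{t\in\mathbb R:|q(t)|\le\eta_L^n\}$ has measure at most $4\eta_L$. This set consists of at most $n$ intervals.

By enlarging these intervals and mollifying at scale $L^{-2}$, we obtain $\chi$ vanishing near them, with the required derivative bounds and with $|\{\chi\ne1\}|\le4\eta_L+O(1/L)$. Where $f\ne0$ we have $e^{-h}\le\eta_L^{-n}$. Finally, $L^C(3/\eta_L)^{\eta_LL}=T^{o(1)}$. ∎

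## 4. Complex geometrical optics solutions

Put $\kappa=T^{3/8}$ and define the symbols
$$v_\pm=\frac{2\xi_+}{|\xi|}\pm\frac{|\xi|}\tau,\qquad\Pi_\pm=1-\psi(\kappa|v_\pm|),$$
$$\mathcal T_\pm=\frac{\Pi_\pm}{|\xi|v_\pm},\qquad\Lambda_\pm=\frac1{|v_\pm|+\kappa^{-1}} .$$
We use the same letters for the corresponding Fourier multipliers. Note that $\mathcal T_+=\tau\Pi_+/p$.

The minus sign corresponds to $-\zeta$, that is, to the frame $(-e_1,-e_2,e_3)$, which has the same law. By (2) and Lemma 3(a), $\mathbb P(|v_\pm(\xi)|\le t)\lesssim t^2$. Hence, uniformly in $\xi\neq0$,
$$|\xi||\mathcal T_\pm|\le2\Lambda_\pm,\qquad\mathbb E\Lambda_\pm\lesssim1,\qquad\mathbb E\Lambda_\pm^2\lesssim L,\qquad\mathbb E(1-\Pi_\pm)\lesssim\kappa^{-2}. \tag{14}$$

**Lemma 7.** *For fixed, compactly supported $f\in L^3$,*
$$\|(1-\Pi_\pm)f\|_2\prec T^{-3/8},\qquad\|\mathcal T_\pm f\|_{H^1}\prec1,\qquad\mathbb E\|\mathcal T_\pm f\|_\infty=o(L),$$
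$$\|\nabla\mathcal T_\pm f\|_3\prec T^{3/16},\qquad\|\nabla\mathcal T_\pm f\|_{18/5}\prec T^{5/16}.$$

*Proof.* We drop the sign. The first two bounds follow from (14), since $|\xi|^{-1}\hat f\in L^2(\mathbb R^3)$.

For dyadic $K>0$ let $\mathcal T_K=\beta(|\xi|/K)\mathcal T$. Let $f_K$ be a slightly wider Littlewood–Paley piece of $f$, so that $\mathcal T_Kf=\mathcal T_Kf_K$. Then $\|f_K\|_3\lesssim K^2\|f\|_1$, and $\|f_K\|_3\to0$ as $K\to\infty$.

Let $j\in\{0,1\}$ and $3\le q\le\infty$. If $K\ge32T$, then $|p|\sim K^2$ on the support of $\mathcal T_K$, and
$$\|\nabla^j\mathcal T_Kf\|_q\lesssim TK^{j-1-3/q}\|f_K\|_3 .$$

For $K<32T$, decompose further into $\mathcal T_{K,\lambda}=\beta(\lambda|v|)\mathcal T_K$, with dyadic $1\lesssim\lambda\lesssim\kappa$. Let $m$ be the symbol of $K^{1-j}\nabla^j\mathcal T_{K,\lambda}$. Its support has measure $O(K^3\lambda^{-2})$, and $|\partial^\alpha m|\lesssim\lambda(\lambda/K)^{|\alpha|}$. Therefore
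$$\|m(D)\|_{L^\infty\to L^\infty}\lesssim\|m\|_2^{1/4}\|\nabla^2m\|_2^{3/4}\lesssim\lambda^{3/2}.$$

Also $\mathbb E|m(\xi)|^2\lesssim1$. By Hausdorff–Young and Hölder, $m(D)$ maps $L^2$ to $L^2(\mathbb P;L^{2q/3})$ with norm $O((K^3\lambda^{-2})^{1/2-3/(2q)})$. Riesz–Thorin interpolation for mixed norms gives
$$\big(\mathbb E\|\nabla^j\mathcal T_{K,\lambda}f\|_q^3\big)^{1/3}\lesssim K^{j-3/q}\lambda^{2/q-1/6}\|f_K\|_3 .$$

Now sum over $K$ and $\lambda$. For $(j,q)=(0,\infty)$ we get $\sum_K\min(1,T/K)\|f_K\|_3=o(L)$. For $(1,3)$ we get $O(L\kappa^{1/2})$. For $(1,18/5)$ we get $O(T^{1/6}\kappa^{7/18})=O(T^{5/16})$. ∎

Frame components such as $A_+$ are linear combinations of fixed functions with bounded coefficients, so the lemma applies to them too.

After an $SU(2)$ change of basis, which preserves $[\cdot,\cdot]$, we have
$$\sigma\cdot c=\begin{pmatrix}c_3&c_-\\c_+&-c_3\end{pmatrix}.$$
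Let $s=(I_N,0)$ and $s'=(0,I_N)$, viewed as $2N\times N$ matrices. Then $(\sigma\cdot\zeta)s=0$ and $(\sigma\cdot\zeta)s'=2\tau s$.

Let $A,M\in L^3$ be supported in $B_0$, and suppose that $V=\sigma\cdot A+M$ satisfies $|V|\le U$. Apply Proposition 4 to both $\zeta$ and $-\zeta$, and let $\chi$ now denote the product of the two cutoffs.

**Proposition 8.** *Let $g=g(x_3)$ be smooth and supported in $\operatorname{supp}\chi$, with $|g^{(j)}|\lesssim L^{2j}$ for $j\le2$. Put*
$$\varphi=-2\mathcal T_\pm A_+,\qquad z=\mp\frac1{2\tau}\big(2g\,(\sigma\cdot D)\mathcal T_\pm(Vs)+(D_3g)s'\big). \tag{15}$$
*With high probability, $\mathcal L_{A,M}u=0$ has a solution $u=e^{\pm i\zeta\cdot x}w\in H^1_{loc}(B)$ such that*
$$w=e^\varphi(gs+z)+r\quad\text{on }B_0 .$$
*Here $r$ is compactly supported in $B$, and*
$$e^{\|\varphi\|_\infty}+\|\varphi\|_{H^1(\mathbb R^3)}\prec1,\qquad\|z\|_{L^3(B)}\prec T^{-13/16},$$
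$$\|U^{2/3}r\|_2+\|\mathcal D_{\pm\zeta}r\|_{Y(U)}\prec T^{-3/8}.$$

*Proof.* We treat the plus sign; for the other, replace $\tau$ by $-\tau$. Lemma 7 gives the bounds on $\varphi$ and $z$, and also $\|z\|_{L^{18/5}(B)}\prec T^{-11/16}$.

Let $y=-\tau^{-1}(\sigma\cdot D)\mathcal T_+(Vs)$. Since $(\sigma\cdot\zeta)Vs=2\tau A_+s$, we have $\varphi s+y=-\tau^{-1}\mathcal D_\zeta\mathcal T_+(Vs)$. Applying $\mathcal D_\zeta$ gives
$$(\sigma\cdot D\varphi)s+\mathcal D_\zeta y=-\Pi_+(Vs).$$
It follows that $f=(\mathcal D_\zeta+V)\big(e^\varphi(gs+z)\big)$ equals
$$e^\varphi\Big(g(1-\Pi_+)(Vs)+(V+\sigma\cdot D\varphi)z+(D_3g)(\sigma\cdot e_3)y+\frac{D_3^2g}{2\tau}s'\Big).$$
This vanishes where $x_3\notin\operatorname{supp}\chi$.

The second term has $L^{18/11}(B)$ norm $\prec T^{3/16-11/16}=T^{-1/2}$. The other terms have $L^2(B)$ norm $\prec T^{-3/8}$. Since $1/9-1/2<-3/8$, we get $\|f\|_{Y(U)}\prec T^{-3/8}$.

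Solve $(\mathcal D_\zeta+V)r_0=-f$ by Proposition 4, and put $w=e^\varphi(gs+z)+r_0$. Then $w\in L^2(B)$ and $Vw\in L^{18/11}(B)$, so Lemma 2 applies. Finally let $r=\eta r_0$, with a fixed $\eta\in C_c^\infty(B)$ equal to $1$ on $B_0$. The bound on $\mathcal D_\zeta r$ follows from the equation, since $|V|\le U$ and $U\ge1$. ∎

## 5. Null-form estimates

The potential $M$ enters (1) at order $T^{-1}$, so the remainders must contribute $o(T^{-1})$. Put
$$d(\xi)=1+\operatorname{dist}(\xi,\Sigma_\zeta),\qquad\|r\|_\zeta=\|r\|_2+\|d^{-1/3}\widehat{\mathcal D_\zeta r}\|_2 ,$$
and define $\|\cdot\|_{-\zeta}$ in the same way.

**Lemma 9.** *Fix $U$ as above and a compactly supported $M\in L^3$. The following hold for all $f$ supported in $B$, all $r_1,r_2$, and all scalar $a\in H^1(\mathbb R^3)$:*

(a) $\ \|d^{-1/3}\hat f\|_2\prec\|f\|_{Y(U)}$;

(b) $\ \int[r_2,Mr_1]\prec T^{-1/3}\|r_1\|_\zeta\|r_2\|_{-\zeta}$;

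(c) $\ \int[as,Mr_1]\prec T^{-2/3}\|a\|_{H^1}\|r_1\|_\zeta$.

*Proof.* For dyadic $1\le\mu\le T$, let $u_\mu$ be the Fourier restriction of $u$ to $\{\mu/2<d\le\mu\}$. This set has measure $O(T\mu^2)$. Let $u^{hi}$ be the restriction to $\{d>T\}$, where $d\gtrsim\langle\xi\rangle$.

(a) By duality it suffices to prove
$$\|U^{1/3}u\|_{L^2(B)}+T^{-1/9}\|u\|_{18/7}\prec\|d^{1/3}\hat u\|_2 .$$
For $u^{hi}$, use $H^{1/3}\subset L^{18/7}$. For $u_\mu$, we have $\|u_\mu\|_{18/7}\lesssim(T\mu^2)^{1/9}\|u_\mu\|_2$.

Also $U^{2/3}\le\mu^{2/3}+w$, where $w=U^{2/3}1_{U>\mu}$ satisfies $\mu^3\|w\|_2^2\le\mu^{4/3}\|U\|_3^3$. Apply Lemma 3(c) and sum over the $O(L)$ values of $\mu$.

(b) Normalise both norms to be $1$. By (2), there are functions $\alpha_j\ge0$ with $\|\alpha_j\|_2\lesssim1$ such that
$$|\hat r_1(\xi)|\le d^{-2/3}\alpha_1(\xi),\qquad|\sigma\cdot(\xi+\zeta)\hat r_1(\xi)|\le d^{1/3}\alpha_1(\xi),$$
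and the same bounds hold for $\hat r_2(-\xi)$ with $\alpha_2(\xi)$.

The anticommutator of $\sigma\cdot e_2$ and $\sigma\cdot(\xi+\zeta)$ is $2(\xi_2+i\tau)$. Hence
$$\tau\,|[v,u]|\lesssim|\sigma\cdot(\xi+\zeta)v|\,|u|+|v|\,|\sigma\cdot(\xi+\zeta)u| . \tag{16}$$

We have $\|r_j^{hi}\|_2\lesssim T^{-2/3}$, $\|r_j^{hi}\|_3\lesssim T^{-1/6}$ and $\|r_j-r_j^{hi}\|_6\lesssim LT^{1/3}$. So Hölder's inequality handles all terms containing a high part.

It remains to treat the pairs $r_{1,\lambda},r_{2,\mu}$, where by symmetry $\lambda\le\mu$. Let $H=(\lambda\mu)^{2/3}T^{-1/3}$ and $M'=M1_{|M|>H}$, so that $\|M'\|_2^2\lesssim H^{-1}$. The bounded part $M-M'$ contributes $O(H(\lambda\mu)^{-2/3})=O(T^{-1/3})$.

Since $M'$ commutes with $\sigma$, (16) bounds its contribution by $C(\lambda\mu)^{-2/3}$ times the Hilbert–Schmidt norm of the kernel
$$T^{-1}(\mu+|\xi'-\xi|)\,|\widehat{M'}(\xi'-\xi)|\,1_{\Sigma^\lambda}(\xi)1_{\Sigma^\mu}(\xi').$$
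By Lemma 3(b), the expected square of this norm is $O(T^{-1}\lambda^2\mu^2H^{-1})=O(H^2)$. Summing over the $O(L^2)$ pairs proves (b).

(c) Normalise $\|r_1\|_\zeta=1$. We use (16), together with $|\sigma\cdot(\xi+\zeta)s|\lesssim|\xi|$ and $d\lesssim\langle\xi\rangle$. The integral is bounded by a constant times
$$\int\min(1,\langle\xi\rangle/T)\,d^{-2/3}\,|\widehat{aM}(-\xi)|\,\alpha_1\,d\xi\lesssim T^{-2/3}\big\|(\langle\xi\rangle/d)^{2/3}\,\widehat{aM}(-\xi)\big\|_2 .$$
Where $\langle\xi\rangle\le8d$, use $\|aM\|_2\lesssim\|a\|_{H^1}$.

For dyadic $8\le\lambda\lesssim T$, the set $S_\lambda=\{\langle\xi\rangle\ge\lambda d\}$ lies in a ball of radius $O(T)$. It contains a given point with probability $O(\lambda^{-2})$. It suffices to bound the operator $a\mapsto1_{S_\lambda}\widehat{aM}(-\cdot)$ from $H^1$ to $L^2$ by a quantity with expectation $O(L\lambda^{-2/3})$.

Frequencies of $a$ above $T^3$ contribute $O(T^{3/2}\|M\|_2T^{-3})$, which is acceptable. For frequencies $\langle\xi\rangle\sim K\le T^3$, split $M$ at height $H=K\lambda^{-2/3}$. The bounded part gives an operator of norm $O(H)$ on $L^2$. The other part has expected squared Hilbert–Schmidt norm $O(\lambda^{-2}K^3H^{-1})=O(H^2)$. Dividing by $K$ and summing over the $O(L)$ values of $K$ finishes the proof. ∎

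## 6. Proof of Theorem 1

Take $U=1+2\sum_j(|A_j|+|M_j|)$ on $B$. Fix $k\in\mathbb R$ and put
$$g_1=\chi(x_3)e^{-ikx_3},\qquad g_2=\chi(x_3),\qquad g=g_1g_2 .$$
Apply Proposition 8 to $(A_1,M_1,g_1)$ with the plus sign, and to $(-A_2,M_2^t,g_2)$ with the minus sign. This gives
$$w_j=a_js+e^{\varphi_j}z_j+r_j,\qquad a_j=g_je^{\varphi_j}.$$
By (1), $\int[w_2,(V_1-V_2)w_1]=0$. Put $\varphi=\varphi_1+\varphi_2$.

### Step 1: the magnetic field

Let $\delta A=A_1-A_2$. We have $\|U^{1/2}(w_j-a_js)\|_{L^2(B_0)}\prec T^{-3/8}$ and $[s,(V_1-V_2)s]=(\delta A)_+I_N$. Therefore
$$\int ge^\varphi(\delta A)_+\prec T^{-3/8}. \tag{17}$$

We remove the exponential by a version of the argument of [ER]. From (15),
$$D_+\varphi=-(\delta A)_++(1-\Pi_+)(A_1)_+-(1-\Pi_-)(A_2)_++\frac1{2\tau}\Delta(\varphi_1-\varphi_2).$$
Test this equation against $g(e^\varphi-1)$, whose $H^1(\mathbb R^3)$ norm is $\prec1$. Since $D_+g=0$, the left side gives
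$$\int D_+\big(g(e^\varphi-1-\varphi)\big)=0 .$$
The function differentiated here lies in $W^{1,1}(\mathbb R^3)$, because $\varphi\in H^1\cap L^\infty$. Thus $\int g(e^\varphi-1)(\delta A)_+\prec T^{-3/8}$.

Combine this with (17) and $|\{\chi\ne1\}|\to0$. We find that $(e_1+ie_2)\cdot\widehat{\delta A}(ke_3)$ tends to zero in probability. This quantity is a continuous function of the frame and does not depend on $L$. So it vanishes for all frames and all $k$.

Using also the frame $(e_1,-e_2,-e_3)$ with $-k$, we get $\xi\times\widehat{\delta A}(\xi)=0$ for all $\xi$. Hence $\nabla\times A_1=\nabla\times A_2$ in $\mathbb R^3$.

### Step 2: change of gauge

Now $A_1-A_2=\nabla\vartheta$, where $\vartheta\in W^{1,3}(\mathbb R^3)$ vanishes outside $B_0$. By Trudinger's inequality, $e^{|\vartheta|}\in L^q(B)$ for all $q<\infty$.

If $u'\in H^1_{loc}$ solves $\mathcal L_{A_2,M_2}u'=0$, then $e^{-i\vartheta}u'$ lies in $W^{1,p}_{loc}$ for all $p<2$ and is annihilated by $\mathcal L_{A_1,M_2}$. By Lemma 2 it lies in $H^1_{loc}$. Thus (H) holds with $A_2$ replaced by $A_1$, and we may assume that $A_1=A_2=A$.

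### Step 3: the matrix potential

Let $\delta M=M_1-M_2$ and expand the identity $\int[w_2,\delta M\,w_1]=0$. By Lemma 9(a), $\|r_1\|_\zeta+\|r_2\|_{-\zeta}\prec T^{-3/8}$. After a fixed cutoff equal to $1$ on $B_0$, we have $\|a_j\|_{H^1}\prec1$.

The term pairing $a_1s$ with $a_2s$ vanishes. The error terms are bounded as follows.

| Pairing | Bound ($\prec$) | Reason |
|---|---|---|
| $z$ with $z$ | $T^{-13/8}$ | Hölder |
| $z$ with $r$ | $T^{-13/16-3/8}$ | Hölder |
| $as$ with $r$ | $T^{-2/3-3/8}$ | Lemma 9(c), for $\pm\zeta$ |
| $r$ with $r$ | $T^{-1/3-3/4}$ | Lemma 9(b) |

All four are $\prec T^{-25/24}$.

The terms pairing $as$ with $z$ remain. The lower block of $(\sigma\cdot D)(\sigma\cdot A+M)s$ is $b+D_+M$, where $b=D_+A_3-D_3A_+$. Inserting (15) and multiplying by $-2\tau$, we get $\int e^\varphi\mathcal I\prec T^{-1/24}$, where
$$\mathcal I=(D_3g)\,\delta M+2g\Big(\delta M\,\mathcal T_+D_+M_1+(\mathcal T_-D_+M_2)\,\delta M+\delta M\,(\mathcal T_+-\mathcal T_-)b\Big).$$

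Put $\Lambda=1+\Lambda_++\Lambda_-$. Let $m$ be any of the symbols $2\xi_+\mathcal T_\pm-1$ or $\xi_j(\mathcal T_+-\mathcal T_-)$. Then
$$|m|\lesssim\Lambda\ \text{ everywhere},\qquad|m|\lesssim T^{-1/8}\Lambda\ \text{ for }|\xi|\le T^{1/2}. \tag{18}$$
For the first type of symbol, use $2\xi_+\mathcal T_\pm-1=\Pi_\pm-1\mp|\xi|^2\mathcal T_\pm/\tau$ and $1-\Pi_\pm\le3\Lambda_\pm/\kappa$. For the second, note that $|v_+-v_-|\le2T^{-1/2}\ll\kappa^{-1}$ when $|\xi|\le T^{1/2}$, and that the gradient of $v\mapsto(1-\psi(\kappa|v|))/v$ is $O(\kappa/(|v|+\kappa^{-1}))$.

Now $\varphi=-2(\mathcal T_+-\mathcal T_-)A_+$. So (14) and (18) give $\|\varphi\|_2\prec T^{-1/8}$, and hence $\|e^\varphi-1\|_6\prec T^{-1/24}$. Since $\|\mathcal I\|_{6/5}\prec1$, we conclude that
$$\int\mathcal I\to0\quad\text{in probability}. \tag{19}$$

**Claim.** *For fixed $f,f'\in L^2$ and $m$ as in (18), $\int gf'\,m(D)f\to0$ in probability.*

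By (14) and (18), the frequencies $|\xi|\le T^{1/2}$ of $f$ contribute $\prec T^{-1/8}$. For the remaining frequencies, replace $g$ by a uniformly bounded mollification with spectrum in $|\xi_3|\le T^{1/10}$. The error is $\prec T^{-1/10}$.

Partition frequency space into cubes of side $T^{1/10}$. After the replacement, a cube for $f$ interacts only with boundedly many cubes for $f'$, all adjacent to its reflection. In $|\xi|\ge T^{1/2}/2$, the functions $v_\pm$ vary by $O(T^{-2/5})\ll\kappa^{-1}$ across neighbouring cubes. So $\Lambda$ is comparable to a constant on neighbouring cubes.

Cauchy–Schwarz on each pair of cubes now bounds the integral by
$$C\int_{|\xi|\ge T^{1/2}/2}\Lambda(\xi)\big(|\hat f(\xi)|^2+|\widehat{f'}(-\xi)|^2\big)\,d\xi .$$
Its expectation tends to zero, because $\mathbb E\Lambda\lesssim1$. This proves the claim.

For the first term of $\mathcal I$, let $\mathsf R(t)=\int_{x_3=t}\delta M$. By the Fourier slice theorem and polar coordinates, $\mathbb E\|\mathsf R'\|_2^2=C\|\delta M\|_2^2$. Integrating by parts in $t$ gives
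$$\Big|\int(D_3g)\,\delta M+k\,\widehat{\delta M}(ke_3)\Big|\le\|\mathsf R'\|_2\,|\{\chi\ne1\}|^{1/2},$$
and the right side tends to zero in probability.

We have $\delta M\,M_1+M_2\,\delta M=M_1^2-M_2^2$. So (19) and the claim show, as in Step 1, that
$$-k\,\widehat{\delta M}(ke_3)+\widehat{(M_1^2-M_2^2)}(ke_3)=0$$
for every $k\in\mathbb R$ and every unit vector $e_3$. Replace $(k,e_3)$ by $(-k,-e_3)$ and subtract. This gives $k\,\widehat{\delta M}(ke_3)=0$, and therefore $M_1=M_2$. ∎
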